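\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Non-rectifiable lines in three-space]{Non-rectifiable lines in complex three-space, and algebraic families of non-equivalent embeddings and group actions}
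\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct polynomial embeddings of $\C$ into $\C^3$ whose image cannot be mapped onto a coordinate axis by a polynomial automorphism. This confirms a conjecture of Abhyankar. There is an example with components of degrees $3$, $5$, $7$, and a very general embedding of any degree at least $7$ has the same property. We also obtain algebraic families, of arbitrarily large dimension, of pairwise non-equivalent embeddings of $\C^k$ into $\C^{k+2}$ and of pairwise non-conjugate algebraic $\C^*$-actions on $\C^n$, $n\ge5$. All these embeddings and actions are holomorphically standard. The obstruction is an analogue of the Alexander polynomial whose coefficients are K\"ahler differentials of $\C$ over $\Q$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results.}

By the theorem of Abhyankar--Moh \cite{AM} and Suzuki \cite{Su}, every polynomial embedding of $\C$ into $\C^2$ becomes linear after a polynomial change of coordinates. The same is true for embeddings of $\C$ into $\C^n$ with $n\ge4$, and more generally of $\C^k$ into $\C^n$ with $n\ge 2k+2$ (Craighero \cite{Cr}, Jelonek \cite{Je}, Kaliman \cite{Ka1}, Srinivas \cite{Sr}). This paper is about the one dimension which these results leave open for the line.

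Unless we say otherwise, maps are algebraic and embeddings are closed.

\begin{definition}
Two embeddings $\C^k\hookrightarrow\C^n$ are \emph{equivalent} if a polynomial automorphism of $\C^n$ maps the image of one onto the image of the other. An embedding is \emph{rectifiable} if it is equivalent to a linear one.
\end{definition}

Abhyankar \cite{Ab} conjectured that there are non-rectifiable embeddings of $\C$ into $\C^3$; the question is part of the embedding problem in Kraft's survey \cite{Kr}. Some of the proposed candidates turned out to be rectifiable, see \cite{BR}. Over the real numbers, Shastri \cite{Sh} obtained non-rectifiable lines by representing knots by polynomials. Over $\C$, neither the topology nor the complex structure of the pair gives an obstruction: Kaliman \cite{Ka2} proved that every polynomial embedding of $\C$ into $\C^3$ is straightened by a \emph{holomorphic} automorphism.

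For holomorphic embeddings much more is known. Non-standard lines were found by Rosay and Rudin \cite{RR} and by Forstneri\v c, Globevnik and Rosay \cite{FGR}. Kutzschebauch and Lodin \cite{KL} constructed holomorphic families of pairwise non-equivalent embeddings, and deduced the existence of families of non-conjugate holomorphic $\C^*$-actions on $\C^n$, $n\ge5$. They record the algebraic question for lines in $\C^3$ as open. Our first result answers it.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] Let $c_1,\dots,c_6\in\C$ be algebraically independent over $\Q$. Then
\[
t\mapsto\bigl(t^3-3t,\;\; t^5+c_1t^4+c_2t^2+c_3t,\;\; t^7+c_4t^4+c_5t^2+c_6t\bigr)
\]
is a non-rectifiable embedding of $\C$ into $\C^3$.
\item[(b)] Let $d\ge7$. Three polynomials of degree $d$ whose $3(d+1)$ coefficients are algebraically independent over $\Q$ define a non-rectifiable embedding of $\C$ into $\C^3$.
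\end{enumerate}
\end{theorem}

In fact the equivalence classes have moduli of unbounded dimension, so that the main phenomenon of \cite{KL} already occurs in the algebraic category.

\begin{theorem}\label{families}
For all $k,m\ge1$ there are a non-empty Zariski open affine set $S\subset\C^m$ and an embedding
\[
S\times\C^k\hookrightarrow S\times\C^{k+2},\qquad (w,t)\mapsto(w,\varphi_w(t)),
\]
such that $\varphi_w$ and $\varphi_{w'}$ are non-equivalent whenever $w\ne w'$.
\end{theorem}

Asanuma \cite{As} showed how to turn a non-rectifiable embedding into a non-linearizable torus action. Applied with parameters, his construction gives the following.

\begin{theorem}\label{actions}
For all $n\ge5$ and $m\ge1$ there is an algebraic family of $\C^*$-actions on $\C^n$, parametrized by a non-empty Zariski open subset of $\C^m$, such that no two members are algebraically conjugate. Every member is holomorphically linearizable, and its fixed point set is an affine line.
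\end{theorem}

Algebraic $\C^*$-actions on $\C^3$ are linearizable \cite{KKMR}. A non-linearizable action on $\C^5$, with a four-dimensional fixed point set, follows from the recent counterexample to Zariski cancellation in \cite{OAI}.

The proofs rest on a sequence of invariants $Z_s$, $s\ge2$, of an embedding. They take values in the de Rham cohomology of the field $\C$ over $\Q$, and they can be read off from a plane projection. Suppose that the first two components of $\varphi=(p,q,r)$ parametrize a plane curve with ordinary nodes only, and that the $i$-th node has parameters $a_i,b_i$. Put
\begin{equation}\label{data}
h_i=r(a_i)-r(b_i),\qquad
\gamma_{ij}=\frac{(a_i-b_j)(b_i-a_j)}{(a_i-a_j)(b_i-b_j)}\quad(i\ne j).
\end{equation}
We shall prove that the absolute differential form
\[
\sum_{i<j<k}\frac{dh_i}{h_i}\wedge\frac{dh_j}{h_j}\wedge\frac{dh_k}{h_k}\wedge
\frac{d\gamma_{ij}}{\gamma_{ij}}\wedge\frac{d\gamma_{jk}}{\gamma_{jk}}\wedge\frac{d\gamma_{ki}}{\gamma_{ki}}\ \in\ \Omega^6_{\C/\Q},
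\]
which represents $\pm\frac16Z_3$, depends only on the equivalence class of $\varphi$.

The invariants are modelled on ideas from topology. Their definition imitates Milnor's description of the Alexander polynomial as a Reidemeister torsion \cite{Mi}, and the higher torsion of families \cite{BL,Ig}. The formula imitates the expression of the Conway weight system through the intersection matrix of a chord diagram \cite{BG}. The degree $6$ was suggested by the one-loop classes on spaces of long knots of higher dimension \cite{SW}. Algebraic analogues of other knot invariants appear in \cite{AK,LR}. None of these papers is used in the proofs.

Section \ref{prep} collects the technical preparations, which are proved in the appendix. In Section \ref{torsion} we define and compute $Z_s$. Theorems \ref{main}, \ref{families} and \ref{actions} are proved in Sections \ref{proofmain}, \ref{prooffam} and \ref{proofact}, and Section \ref{concl} contains some remarks and open questions.

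\section{Technical preparations}\label{prep}

We use the following notation throughout.
\begin{itemize}
\item $\Lambda=\Omega^*_{\C/\Q}$ is the de Rham algebra of $\C$ over $\Q$, and $\Lambda^+$ is its ideal of forms of positive degree. The differentials of a transcendence basis form a $\C$-basis of $\Lambda^1$. In particular $dc=0$ if and only if $c\in\overline\Q$.
\item For a smooth complex variety $U$, we write $\Omega_U=\Omega^*_{U/\Q}$ for the sheaf of \emph{absolute} differential forms in the Zariski topology. Modulo $\Lambda^+$ it is the usual algebraic de Rham complex. Morphisms of complex varieties act $\Lambda$-linearly on these complexes.
\item $\dlog f=df/f$. We mostly omit the sign $\wedge$.
\item $R=\Lambda[u,u^{-1}]$, where $\deg u=-2$ and $du=0$.
\item $\cH=\bigoplus_{s\ge2}u^sH^{2s}(\Lambda)$. We regard it as the quotient of $H^0(R)$ obtained by discarding the terms with $u^0$ and $u^1$.
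\end{itemize}

\subsection{Logarithmic forms}
The first lemma allows us to compare the invariants as forms, and not only as cohomology classes.

\begin{lemma}\label{log}
A $\Q$-linear combination of forms $\dlog f_1\cdots\dlog f_j$, with $f_i\in\C^*$, which is exact in $\Lambda$ is zero.
\end{lemma}

\subsection{Torsion of layered modules}
A differential graded (dg) $\Lambda$-module $P$ is called \emph{perfect} if $P\cong\Lambda\otimes_\C P_0$ as a graded module, with $P_0$ bounded, and if $P/\Lambda^+P$ has finite-dimensional cohomology. For $U$ smooth and affine, $\Omega(U)$ is perfect. So is the complex of forms with logarithmic poles along a normal crossing divisor. Indeed, both are free because the relative cotangent sequence splits, and modulo $\Lambda^+$ they compute the cohomology of $U$ and of the complement of the divisor, respectively \cite{Gr,De}.

A \emph{layered module} is a dg $R$-module with a finite decomposition
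\[
M=\bigoplus_\alpha R\otimes_\Lambda P_\alpha,\qquad P_\alpha\text{ perfect},
\]
whose differential is triangular for some ordering of the summands and has the differentials of the $P_\alpha$ on the diagonal. The summands are the \emph{layers}. Only the off-diagonal part of the differential may involve $u$. If it does not, we call $M$ \emph{constant}. A map is constant if it does not involve $u$. A \emph{block filtration} of $M$ is a chain of subcomplexes each of which is a sum of layers.

\begin{proposition}\label{tau}
There are an element $\tau(M)\in\cH$ for each contractible layered module $M$, and a class of homotopy equivalences between layered modules, called \emph{simple}, with the following properties.
\begin{enumerate}
\item If $M\to N$ is simple and $M,N$ are contractible, then $\tau(M)=\tau(N)$.
\item Compositions of simple maps are simple. A chain map which respects block filtrations and is simple on all successive quotients is simple.
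\item A constant chain map between constant modules is simple if it is a quasi-isomorphism modulo $\Lambda^+$.
\item If $\kappa$ is a nilpotent chain endomorphism of degree $2$ of a perfect module $P$, then $e^{u\kappa}$ is a simple automorphism of $R\otimes_\Lambda P$.
\item $\tau$ is additive on direct sums. Suppose that $M$ has two layers $R^j$, generated by closed elements in one even and one odd degree respectively, and that the differential maps the first to the second by an invertible matrix $f$. Then $\tau(M)=\tr\bigl(f^{-1}\,u\partial_uf\bigr)$.
\end{enumerate}
\end{proposition}

\subsection{Nodal plane curves}
A pair of polynomials $(p,q)$ is called \emph{nodal} if it maps $\C$ birationally onto a plane curve whose only singularities are ordinary nodes. Then $(p,q,r)$ is a finite immersion for every polynomial $r$. It is an embedding exactly when all the numbers $h_i$ of \eqref{data} are non-zero. We set
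\[
\theta_i=\dlog h_i,\qquad \eta_{ij}=\eta_{ji}=\dlog\gamma_{ij},\qquad W_{ijk}=\eta_{ij}\eta_{jk}\eta_{ki}.
\]

\begin{lemma}\label{nodal}
Let $a_1,b_1,\dots,a_l,b_l$ be distinct complex numbers and $d\ge2l+1$. Let $L$ be the space of polynomials $f$ of degree at most $d$ with $f(a_i)=f(b_i)$ for all $i$. Then $\dim L=d+1-l$, the elements of $L$ identify no further pair of points, and a general pair in $L^2$ is nodal.
\end{lemma}

\begin{lemma}\label{indep}
Give $(a_3,b_3)$ finitely many values in $\Q^2$, all the entries being distinct. The resulting rational $3$-forms $W_{123}$ in the variables $a_1,b_1,a_2,b_2$ are linearly independent over $\C$. In particular, $W_{123}\ne0$ in $\Lambda^3$ if $a_1,b_1,\dots,a_3,b_3$ are algebraically independent.
\end{lemma}

\section{The torsion of an embedding}\label{torsion}

\subsection{Definition and invariance}
Let $C\subset\C^n$ be a closed irreducible subvariety of codimension two, and let $E=\C^n\setminus C$. For an open set $U\subset\C^n$ consider the Gersten complex
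\[
K_2\bigl(\C(U)\bigr)\xrightarrow{\ \partial\ }\bigoplus_{\operatorname{codim}Y=1}\C(Y)^*\xrightarrow{\ \operatorname{div}\ }\bigoplus_{\operatorname{codim}Y=2}\Z .
\]
Here $\partial$ is the tame symbol, normalized so that $\partial_Y\{F,g\}=g|_Y$ if $F$ is a local equation of $Y$ and $g$ is a unit along $Y$. We use two standard facts \cite{Qu,Ro}. The complex is exact in the middle locally on $U$. For $U=\C^n$ it is exact in the middle and $\operatorname{div}$ is onto.

Put $\dlog\{f,g\}=\dlog f\,\dlog g$. If $\xi\in K_2$ has trivial tame symbols on an open subset of a smooth variety, then $\dlog\xi$ is regular there. Indeed, along a prime divisor with local equation $F$, the element $\xi$ is a sum of symbols of units and of a symbol $\{F,1+Ff\}$ with $f$ regular. So $\dlog\xi$ is regular in codimension one, hence everywhere.

Choose an element $g$ of the middle term with $\operatorname{div}g=C$. It is unique up to $\partial\xi_0$ with $\xi_0\in K_2(\C(\C^n))$. Locally on $E$ we have $g=\partial\xi$. Let $\cP$ be the sheaf on $E$ of closed rational $2$-forms $\beta$ which locally differ from $\dlog\xi$ by a regular form. Two sections of $\cP$ differ by a closed regular form. Therefore
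\[
\cL=e^{u\beta}\,\Omega_E[u,u^{-1}],\qquad\beta\text{ a local section of }\cP,
\]
is a well defined sheaf of dg $R$-modules. (Every form of positive degree is nilpotent, so the exponentials are finite sums.) It plays the role of the rank one local system on a knot complement.

Choose a finite cover of $E$ by affine open sets $U_i$ on which $\cP$ has sections, and choose a section $\beta_I$ on each intersection $U_I$. Multiplication by $e^{u\beta_I}$ identifies $R\otimes_\Lambda\Omega(U_I)$ with $\cL(U_I)$. In this way the alternating \v Cech complex $\check C(\cL)$ becomes a layered module.

\begin{definition}
If $\check C(\cL)$ is contractible, we define $Z_s(C)\in H^{2s}(\Lambda)$ by
\[
\tau\bigl(\check C(\cL)\bigr)=-\sum_{s\ge2}Z_s(C)\,u^s .
\]
\end{definition}

\begin{proposition}\label{inv}
Neither the contractibility of $\check C(\cL)$ nor the classes $Z_s(C)$ depend on the choices made. They are unchanged if $C$ is replaced by its image under a polynomial automorphism of $\C^n$, or by $C\times\C\subset\C^{n+1}$.
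\end{proposition}

\begin{proof}
A change of the forms $\beta_I$ multiplies each layer by $e^{u\kappa}$ with $\kappa$ a closed regular $2$-form. This is a simple map by Proposition \ref{tau}(2),(4).

Next add one affine open set $U_0$ to the cover, with a section $\beta_0$ of $\cP$. We may use $\beta_0$ on all intersections which involve $U_0$. The larger \v Cech complex projects onto the smaller one. Up to a shift, the kernel is the augmented \v Cech complex of $\Omega_{U_0}[u,u^{-1}]$ for the cover of $U_0$ by the sets $U_0\cap U_i$. It is constant, and it is acyclic modulo $\Lambda^+$ because $U_0$ is affine. Thus the projection is simple by Proposition \ref{tau}(2),(3). Any two covers can now be compared with their union.

Replacing $g$ by $g+\partial\xi_0$ adds $\dlog\xi_0$ to all sections of $\cP$, and leaves the layered module unchanged. This proves independence of the choices.

An automorphism of $\C^n$ carries all the data for $C$ to data for its image, and acts $\Lambda$-linearly. Finally, the data for $C$ pull back to data for $C\times\C$. On each layer the pullback is the map $\Omega(U_I)\to\Omega(U_I\times\C)$, which is simple by Proposition \ref{tau}(3).
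\end{proof}

\subsection{Computation from a plane projection}

\begin{theorem}\label{formula}
Let $C$ be the image of an embedding $(p,q,r):\C\to\C^3$ with $(p,q)$ nodal. Then $\check C(\cL)$ is contractible, and for $s\ge2$ the class $Z_s(C)$ is represented by
\[
\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\eta_{i_1i_2}\theta_{i_2}\;\eta_{i_2i_3}\theta_{i_3}\cdots\eta_{i_si_1}\theta_{i_1}.
\]
\end{theorem}

\begin{proof}
We replace $\check C(\cL)$, by a chain of simple maps, by a small explicit complex.

\smallskip
\emph{Step 1: the residue sequence.}
Let $\Gamma=\{F(x,y)=0\}$ be the plane curve, and let $\Sigma\subset\C$ be the set of all $a_i$ and $b_i$. The cylinder $\Gamma\times\C$ has normalization $\C^2$, with coordinates $t,z$. The rational function $g=z-r(t)$ on the cylinder has divisor $C$, and we use it to define $\cP$. Write
\[
\lambda=\dlog(z-r(t)),\qquad \lambda_c=\dlog(z-r(c))\quad(c\in\Sigma).
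\]

Let $Y=(\Gamma\times\C)\cap E$, a divisor with normal crossings in $E$. Let $\tilde Y$ be its normalization and $\ell$ its singular locus. The curve $\ell$ is a disjoint union of vertical lines over the nodes, with the two points $z=r(a_i),r(b_i)$ removed from the $i$-th line. On $E$ we have the sheaves
\[
\cG^0=\Omega_E(\log Y),\qquad \cG^1=\Omega_{\tilde Y}(\log\{t\in\Sigma\}),\qquad \cG^2=\Omega_\ell,
\]
where direct images are understood. The usual residue sequence
\begin{equation}\label{res}
0\to\Omega_E\to\cG^0\xrightarrow{\Res}\cG^1\xrightarrow{\Res}\cG^2\to0
\end{equation}
is exact on every affine open set. Its last map is the sum of the residues at $t=a_i$ and $t=b_i$.

We take residues from the right: $\Res(\alpha_0+\alpha_1\dlog f)=\alpha_1|_{f=0}$ for regular $\alpha_0,\alpha_1$. Then $\Res$ is left linear and commutes with $d$. We add $j$ to all degrees in $\cG^j$, so that $\Res$ has degree zero. In total complexes, a map to the next term is multiplied by $(-1)^{\deg}$ of its argument.

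\smallskip
\emph{Step 2: the twisted residue sequence.}
Consider a node with parameters $a,b$. In an \'etale neighborhood of it in the plane, fix a factorization $F=F_aF_b$ into equations of the two branches. Fix also functions $r_a,r_b$ which restrict to $r(t)$ on the respective branches, and put $g_a=z-r_a$, $g_b=z-r_b$. These are units near $\ell$.

A local section $\beta=\beta^0$ of $\cP$ is a closed section of $\cG^0$. It determines closed $2$-forms $\beta^1$ and $\beta^2$ in $\cG^1$ and $\cG^2$ by
\begin{align*}
\beta^1&=(\beta-\dlog F\,\dlog\tilde g)|_{\tilde Y},\\
\beta^2&=(\beta-\dlog F_a\,\dlog g_a-\dlog F_b\,\dlog g_b)|_\ell .
\end{align*}
In the first line $\tilde g$ is any local extension of $g$ near a smooth point of $Y$; its choice does not affect the restriction. The two forms in parentheses are regular, by the remark on tame symbols above. On the branch through $t=a$ we have
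\begin{equation}\label{beta}
\beta^1=\dlog F_b\,(\dlog g_b-\dlog g_a)+(\text{a regular form restricting to }\beta^2),
\end{equation}
and symmetrically at $t=b$. In particular $\beta^1$ has logarithmic poles.

Define maps $\delta_j:\cG^{j-1}[u,u^{-1}]\to\cG^j[u,u^{-1}]$ by
\[
\delta_j=e^{u\beta^j}\circ\Res\circ\, e^{-u\beta^{j-1}},\qquad j=1,2.
\]
Adding a closed regular form to $\beta$ adds its restrictions to $\beta^1$ and $\beta^2$. Hence $\delta_1,\delta_2$ do not depend on $\beta$, and are defined on all of $E$. They make $\cG^\bullet[u,u^{-1}]$ a resolution of $\cL$, which we denote by $\cG$.

The \v Cech complex $\check C(\cG)$ is a layered module with layers $R\otimes_\Lambda\cG^j(U_I)$. The inclusion
\begin{equation}\label{map1}
\check C(\cL)\to\check C(\cG)
\end{equation}
is simple. To see this, filter both sides by the index sets $I$. On the quotient belonging to $I$, the map is the constant quasi-isomorphism given by \eqref{res}, followed by multiplication of the $j$-th layer by $e^{u\beta_I^j}$. Both factors are simple by Proposition \ref{tau}(2)--(4).

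\smallskip
\emph{Step 3: global sections.}
Let $A$ be the complex of global forms on the $(x,y)$-plane with logarithmic poles along $\Gamma$. Let $B$ be the complex of global forms on the $t$-line with logarithmic poles along $\Sigma$. Put $N=\bigoplus_i\Lambda$, with one summand for each component of $\ell$, and $N'=\bigoplus_{c\in\Sigma}\Lambda\lambda_c$. Then
\[
G^0=A,\qquad G^1=B\oplus B\lambda,\qquad G^2=N\oplus N'
\]
are perfect modules of global sections of $\cG^0,\cG^1,\cG^2$. Modulo $\Lambda^+$, the complex $\check C(\cG^j)$ computes the de Rham cohomology of
\[
(\C^2\setminus\Gamma)\times\C,\qquad (\C\setminus\Sigma)\times\C^*,\qquad \ell,
\]
for $j=0,1,2$ respectively; in the second space the coordinate on $\C^*$ is $g$. By the K\"unneth formula, $G^j\to\check C(\cG^j)$ is a quasi-isomorphism modulo $\Lambda^+$.

We compute $\delta_1$ and $\delta_2$ on these modules. For $\alpha\in A$,
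\begin{equation}\label{d1}
\delta_1\alpha=\Res\bigl((1-u\dlog F\,\dlog\tilde g)\,\alpha\bigr)=\Res\alpha+u\Res(\alpha\,\dlog F)\,\lambda .
\end{equation}
At a node with parameters $a,b$, put
\[
\spe_a\omega=\Res_{t=a}(\omega\,\dlog F_b),\qquad \spe_b\omega=\Res_{t=b}(\omega\,\dlog F_a).
\]
If $\omega$ is regular at $t=a$, then $\spe_a\omega$ is just its restriction. By \eqref{beta}, the component of $\delta_2\omega$ at this node is
\begin{equation}\label{d2}
\Res_a\omega+\Res_b\omega+u\,(\spe_a\omega-\spe_b\omega)(\lambda_b-\lambda_a).
\end{equation}
For $\omega\in B$ this lies in $R\otimes_\Lambda G^2$, and its term with $u$ lies in $R\otimes_\Lambda N'$.

Now put $h=r(a)-r(b)$ and $\theta=\dlog h$. The functions $(z-r(b))/h$ and $(z-r(a))/h$ differ by $1$. So $(\lambda_a-\theta)(\lambda_b-\theta)=0$, that is,
\[
\lambda_a\lambda_b=\theta\,(\lambda_b-\lambda_a).
\]
For $\omega\in B$ we have $\Res_a(\omega\lambda)=-(\Res_a\omega)\lambda_a$ and $\spe_a(\omega\lambda)=(\spe_a\omega)\lambda_a$. Substituting into \eqref{d2} and summing over the nodes, we obtain
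\begin{equation}\label{d3}
\delta_2(\omega\lambda)=-\sum_{c\in\Sigma}(\Res_c\omega)\lambda_c+u\sum_j(\spe_{a_j}\omega-\spe_{b_j}\omega)\,\theta_j\,\mu_j,
\end{equation}
where $\mu_j=\lambda_{b_j}-\lambda_{a_j}$.

These formulas show that the modules $R\otimes_\Lambda G^j$ form a complex $G$ under $\delta_1,\delta_2$. We give it the five layers $A,B,B\lambda,N,N'$. Filtering by $j$, we see from Proposition \ref{tau}(2),(3) that
\begin{equation}\label{map2}
G\to\check C(\cG)
\end{equation}
is simple.

\smallskip
\emph{Step 4: a finite complex.}
Put $e_c=\dlog(t-c)$ for $c\in\Sigma$. Let $M\subset G$ be the free $R$-module generated by the closed forms
\[
1\in A,\qquad \lambda,\ e_c\lambda\in B\lambda,\qquad \lambda_c\in N'\qquad(c\in\Sigma).
\]
By \eqref{d1} and \eqref{d3} it is a subcomplex, with
\[
\delta_1(1)=u\lambda,\qquad\delta_2(\lambda)=0,\qquad\delta_2(e_c\lambda)=-(1-uT)\lambda_c .
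\]
Here $T$ is the endomorphism of $N'$, with entries in $\Lambda^2$, given by
\[
T\lambda_c=\sum_j(\spe_{a_j}e_c-\spe_{b_j}e_c)\,\theta_j\,\mu_j .
\]

The inclusion $M\to G$ is simple. Indeed, $N'$ and $B\lambda\oplus N'$ define a block filtration of $G$, and we filter $M$ accordingly. On $N'$ the inclusion is the identity. On the next quotient it is a quasi-isomorphism modulo $\Lambda^+$, because $1$ and the $e_c$ form a basis of the cohomology of $\C\setminus\Sigma$. The last quotient of $G$ is $A\to B\to N$ with the untwisted residue maps, by \eqref{d1} and \eqref{d2}. This is the residue resolution of $\Omega(\C^2)$, so it is quasi-isomorphic to $\Lambda\cdot1$ modulo $\Lambda^+$. Thus Proposition \ref{tau}(2),(3) applies.

The complex $M$ is the direct sum of two complexes as in Proposition \ref{tau}(5), with matrices $u$ and $\pm(1-uT)$. The generators $1$ and $e_c\lambda$ have the even total degrees $0$ and $4$. Since $T$ is nilpotent, both summands are contractible. Using \eqref{map1} and \eqref{map2}, we conclude that $\check C(\cL)$ is contractible and that
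\[
\tau\bigl(\check C(\cL)\bigr)=\tau(M)=-\sum_{s\ge2}u^s\tr T^s\qquad\text{in }\cH .
\]

The image of $T$ lies in the span of the $\mu_j$, so the traces can be computed there. We have $T\mu_i=\sum_j\eta_{ij}\theta_j\mu_j$, where for $i\ne j$
\[
(\spe_{a_j}-\spe_{b_j})(e_{b_i}-e_{a_i})=\dlog\frac{(a_j-b_i)(b_j-a_i)}{(a_j-a_i)(b_j-b_i)}=\eta_{ij},
\]
and where $\eta_{ii}$ stands for some element of $\Lambda^1$. Since $\theta_j^2=0$, only sequences of distinct indices contribute to $\tr T^s$. For $s\ge2$ the entries $\eta_{ii}$ therefore do not occur, and we get the stated formula.
\end{proof}

For $s=3$ each summand equals $\theta_i\theta_j\theta_kW_{ijk}$ up to a universal sign. This product is symmetric in $i,j,k$: a transposition changes the sign of both $\theta_i\theta_j\theta_k$ and $W_{ijk}$. So $Z_3(C)$ is the class of $\pm6\zeta$, where
\begin{equation}\label{zeta}
\zeta=\zeta(p,q,r)=\sum_{i<j<k}\theta_i\theta_j\theta_k\,W_{ijk}\in\Lambda^6 .
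\end{equation}
The embedding $(t,0,0)$ has no nodes. Combining Proposition \ref{inv}, Theorem \ref{formula} and Lemma \ref{log}, we arrive at the statement that will be used from now on.

\begin{proposition}\label{key}
Let $\varphi,\varphi':\C\to\C^3$ be embeddings whose first two components are nodal, and let $k\ge1$. If $\varphi\times\mathrm{id}$ and $\varphi'\times\mathrm{id}$ are equivalent embeddings of $\C^k$ into $\C^{k+2}$, then $\zeta(\varphi)=\zeta(\varphi')$ in $\Lambda^6$. If $\varphi\times\mathrm{id}$ is rectifiable, then $\zeta(\varphi)=0$.
\end{proposition}

\section{Proof of the main theorem.}\label{proofmain}

Both parts of Theorem \ref{main} follow from one criterion.

\begin{lemma}\label{crit}
Let $(p,q)$ be nodal, and let $K\subset\C$ be a subfield containing all $a_i$ and $b_i$. Let $r=\sum_\nu y_\nu r_\nu$, where $r_\nu\in K[t]$ and the $y_\nu\in\C$ are algebraically independent over $K$. Regard the $h_i$ as $K$-linear forms in the $y_\nu$. Suppose that $h_1,h_2,h_3$ are linearly independent, that no other $h_i$ lies in their span, and that $W_{123}\ne0$. Then $(p,q,r)$ is a non-rectifiable embedding.
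\end{lemma}

\begin{proof}
All $h_i$ are non-zero, so the map is an embedding. The form $\zeta$ lies in $\Omega^6_{K(y)/\Q}$, which injects into $\Lambda^6$, and the $W_{ijk}$ come from $K$. Complete $h_1,h_2,h_3$ to a system of linear coordinates, and take the residues of $\zeta$ along $h_1=0$, $h_2=0$ and $h_3=0$ in turn. The other $h_i$ are units at the generic points of these linear subspaces. So only one term of \eqref{zeta} contributes, and the result is $\pm W_{123}\ne0$. Now apply Proposition \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $p=t^3-3t$ and $q=t^5+c_1t^4+c_2t^2+c_3t$. We first find the nodes.

Two distinct numbers $a,b$ satisfy $p(a)=p(b)$ exactly when $a+b=-\rho$ and $ab=\rho^2-3$ for some $\rho$. The common value of $p$ is then $\rho^3-3\rho$. The quotients $(a^j-b^j)/(a-b)$ for $j=1,2,4,5$ are
\[
1,\qquad -\rho,\qquad \rho^3-6\rho,\qquad -\rho^4+3\rho^2+9 .
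\]
Hence $q(a)=q(b)$ means that
\[
\rho^4-c_1\rho^3-3\rho^2+(6c_1+c_2)\rho-9-c_3=0 .
\]
The roots $\rho_1,\dots,\rho_4$ form a generic point, over $\Q$, of the quadric $\sum_{i<j}\rho_i\rho_j=-3$. So any three of them are algebraically independent. They give four singular points with distinct first coordinates, each with at least two branches.

The semigroup generated by $3$ and $5$ omits only $1,2,4,7$. Thus $t,t^2,t^4,t^7$ span $\C[t]/\C[p,q]$, and the sum of the $\delta$-invariants of the curve is at most $4$. It follows that the four points are ordinary nodes and that there are no other singularities. It also follows that $r\mapsto(h_1,\dots,h_4)$, which is onto $\C^4$ by interpolation and vanishes on $\C[p,q]$, is an isomorphism on the span of $t,t^2,t^4,t^7$.

Multiplying the third component by a constant does not change the equivalence class. We multiply it by a number transcendental over $\Q(c_1,\dots,c_6)$. Its four coefficients then become algebraically independent over the algebraic closure $K$ of $\Q(c_1,c_2,c_3)$. By Lemma \ref{crit}, it remains to show that $W_{123}\ne0$.

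Let $\omega$ be a primitive cube root of unity and write $\rho_i=s_i+s_i^{-1}$. Then $s_1,s_2,s_3$ are algebraically independent, and
\[
a_i=\omega s_i+(\omega s_i)^{-1},\qquad b_i=\omega^{-1}s_i+\omega s_i^{-1}.
\]
From the identity $v+v^{-1}-w-w^{-1}=(v-w)(vw-1)/(vw)$ we get
\[
\gamma_{ij}=\frac{H(s_i/s_j)}{H(s_is_j)},\qquad H(v)=\frac{v^2+v+1}{(v-1)^2}.
\]
Regard $W_{123}$ as a rational form in $s_1,s_2,s_3$ over $\overline\Q$. Along $s_1=\omega s_2$, the function $\gamma_{12}$ has a simple zero while $\gamma_{23}$ and $\gamma_{13}$ are units. The residue there is
\[
\pm\dlog\frac{H(s_2/s_3)}{H(s_2s_3)}\;\dlog\frac{H(\omega s_2/s_3)}{H(\omega s_2s_3)} .
\]
Along $s_3=s_2$ these two functions have orders $-2$ and $1$. The second residue is therefore
\[
\pm\dlog\bigl(H(s_2^2)\,H(\omega s_2^2)^2\bigr).
\]
The function in parentheses vanishes where $s_2^2=\omega$, so it is not constant. Hence $W_{123}\ne0$.
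\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Any two such triples are conjugate under a field automorphism of $\C$. Field automorphisms preserve both the property of being an embedding and rectifiability. So it suffices to treat one triple.

Choose $a_1,b_1,\dots,a_3,b_3$ algebraically independent, and let $L$ be as in Lemma \ref{nodal} with $l=3$. Let $(p,q)$ be a generic point of $L^2$ over the field generated by these six numbers. It is a nodal pair. The field generated by the six numbers and the coefficients of $p,q$ has transcendence degree $6+2(d-2)=2(d+1)$. The six numbers are parameters of nodes, so they are algebraic over the field of coefficients. Hence the coefficients of $p$ and $q$ are algebraically independent.

Let $K$ be the algebraic closure of the field of coefficients, and let $r$ have degree $d$ and coefficients algebraically independent over $K$. The common kernel of the linear forms $h_1,h_2,h_3$ is $L$. By Lemma \ref{nodal} it has codimension three, and no other $h_i$ vanishes on it. By Lemma \ref{indep} we have $W_{123}\ne0$. So Lemma \ref{crit} applies.
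\end{proof}

\section{Families of non-equivalent embeddings}\label{prooffam}

We fix the plane projection and let some of the numbers $h_j$ vary. The nodes are arranged so that $\zeta$ depends linearly on the corresponding forms $\theta_j$ and determines them.

\begin{proof}[Proof of Theorem \ref{families}]
Let $J=\{1,\dots,m\}\times\{1,2,3\}$, and let $I$ be a further index set with $6m+1$ elements. For $j\in J$ choose rational numbers $a_j,b_j$, all distinct. For $i\in I$ choose complex numbers $a_i,b_i,h_i$, all algebraically independent. By Lemma \ref{nodal} there is a nodal pair $(p,q)$ which has these pairs $(a_l,b_l)$ among its nodes. For each of the remaining nodes put $h_l=1$.

Let $c_1,c_2,c_3\in\C$ be linearly independent over $\overline\Q$, and set
\[
S=(\C\setminus\{c_1,c_2,c_3\})^m,\qquad h_j(w)=w_\mu-c_\nu\quad\text{for }j=(\mu,\nu)\in J .
\]
By interpolation there is a polynomial $r_w(t)$, depending affinely on $w$, with $r_w(a_l)-r_w(b_l)=h_l$ at every node. The map $(w,t)\mapsto(w,p(t),q(t),r_w(t))$ is a finite injective immersion of $S\times\C$ into $S\times\C^3$, hence an embedding. Let $\varphi_w$ be the product of $(p,q,r_w)$ with the identity of $\C^{k-1}$.

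Suppose that $\varphi_w$ and $\varphi_{w'}$ are equivalent, and put
\[
\xi_j=\dlog\bigl(h_j(w)/h_j(w')\bigr)\in\Lambda^1\qquad(j\in J).
\]
The remaining nodes have $\theta_l=0$. Moreover $\eta_{jj'}=0$ for $j,j'\in J$, because $\gamma_{jj'}$ is rational. So Proposition \ref{key} and \eqref{zeta} give
\begin{equation}\label{rel}
\sum_{\{i,i'\}\subset I}\ \sum_{j\in J}\theta_i\theta_{i'}\,\xi_j\,W_{ii'j}=0 .
\end{equation}

We claim that all $\xi_j$ vanish. Extend the forms $\theta_i,da_i,db_i$ $(i\in I)$ to a basis of $\Lambda^1$. Fix a basis element $e$, and let $y_j\in\C$ be its coefficient in $\xi_j$. There is at most one index $l\in I$ with $e\in\{\theta_l,da_l,db_l\}$.

Take two indices $i,i'\in I$ different from $l$. Apply to \eqref{rel} the algebra homomorphism which fixes $e$ and the six basis elements with index $i$ or $i'$, and kills all other basis elements. A term belonging to a different pair contains a factor $\eta_{i''j}$ with $i''\in I\setminus\{i,i'\}$, together with $\theta_{i''}$. The first is a combination of $da_{i''}$ and $db_{i''}$, so at least one of these two factors is killed. In what is left we take the coefficient of $\theta_i\theta_{i'}e$, and find
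\begin{equation}\label{rel2}
\sum_{j\in J}y_jW_{ii'j}=0 .
\end{equation}

By Lemma \ref{indep}, the forms $W_{ii'j}$, $j\in J$, are the values at $(a_i,b_i,a_{i'},b_{i'})$ of $3m$ linearly independent rational forms on $\C^4$ defined over $\Q$. Evaluation at $3m$ suitable points is injective on their span, since each new point can be chosen to lower the dimension of the kernel. This is a Zariski open condition defined over $\Q$, so it holds for points with algebraically independent coordinates. There are $3m$ disjoint pairs $\{i,i'\}$ in $I$ which avoid $l$. Hence \eqref{rel2} forces $y_j=0$ for all $j$. As $e$ was arbitrary, the claim follows.

Thus each quotient $(w_\mu-c_\nu)/(w'_\mu-c_\nu)$ is an algebraic number. If $w_\mu\ne w'_\mu$, these quotients are different from $1$. Solving for $c_\nu$ gives $c_1,c_2,c_3\in\overline\Q w_\mu+\overline\Q w'_\mu$, which contradicts their linear independence. So $w=w'$.
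\end{proof}

\section{Families of algebraic $\C^*$-actions on affine space}\label{proofact}

We use the Rees algebra construction of Asanuma \cite{As}. Its holomorphic counterpart is due to Derksen and Kutzschebauch \cite{DK}, and was carried out with parameters in \cite[Section 5]{KL}.

\begin{proof}[Proof of Theorem \ref{actions}]
Take the family of Theorem \ref{families} with $k=1$. Let $C_w=\varphi_w(\C)$, and let $\mathfrak a\subset\hol(S\times\C^3)$ be the ideal of the total image. Put
\[
X=\Spec\hol(S\times\C^3)[v,\mathfrak a/v].
\]
The total image is smooth over $S$. Therefore the fibre $X_w$ is obtained by the same construction from the ideal of $C_w$.

We first show that $X\times\C\cong S\times\C^5$ over $S$. With a new variable $\sigma$, the product $X\times\C$ results from applying the construction to the ideal $(\mathfrak a,\sigma)$ on $S\times\C^3\times\C$; the coordinate on the extra factor is $\sigma/v$. Choose $f\in\hol(S\times\C^3)$ with $f(w,\varphi_w(t))=t$. The composition of the two shears
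\[
(w,x,\sigma)\mapsto(w,x,\sigma+f(w,x)),\qquad(w,x,\sigma)\mapsto(w,x-\varphi_w(\sigma),\sigma)
\]
maps the zero set of $(\mathfrak a,\sigma)$ onto $\{x=0\}$. For this subvariety the construction gives the polynomial ring $\hol(S)[\sigma,v,x_1/v,x_2/v,x_3/v]$, as required.

Now let $\C^*$ act on $X\times\C^{n-4}\cong S\times\C^n$ with weight $0$ on $\hol(S\times\C^3)$, weight $2$ on $v$, and weight $1$ on the last $n-4$ coordinates. This is an algebraic family of actions on $\C^n$.

For a fixed parameter $w$, the fixed point set of $-1\in\C^*$ is $X_w$. The quotient $X_w/\!/\C^*$ is $\C^3$, and the fixed point set of $\C^*$ maps isomorphically onto $C_w$. So the conjugacy class of the action determines the pair $(\C^3,C_w)$ up to isomorphism. By Theorem \ref{families}, no two of the actions are conjugate.

Finally, by \cite{Ka2} there is a holomorphic automorphism of $\C^3$ which maps $C_w$ onto a coordinate axis. It lifts to an equivariant biholomorphism of $X_w$ onto the space built from the axis, because the construction does not depend on the choice of holomorphic generators of the ideal (see \cite[Section 5]{KL}). That space is the representation with weights $0,2,-2,-2$. Hence every action in the family is holomorphically linearizable.
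\end{proof}

\section{Concluding remarks}\label{concl}

Theorem \ref{main}(a) holds over every field of characteristic zero which contains six algebraically independent elements. Indeed, a rectifying automorphism would be defined over a finitely generated subfield, and such a field embeds into $\C$.

The invariants $Z_s$ vanish for embeddings defined over $\overline\Q$. So our method does not decide whether Shastri's trefoil $(t^3-3t,\,t^4-4t^2,\,t^5-10t)$ is rectifiable over $\C$, and it leaves open whether there are non-rectifiable lines over $\overline\Q$. It also gives no information on embeddings of codimension one.

The form $\zeta$ is the image under $\dlog$ of the element
\[
\sum_{i<j<k}\{h_i,h_j,h_k,\gamma_{ij},\gamma_{jk},\gamma_{ki}\}
\]
of the Milnor $K$-group $K_6^M(\C)$. It would be interesting to know whether this element is itself an invariant, and which further invariants are needed to classify lines in $\C^3$.

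\section{APPENDIX: proofs of the technical preparations}

\subsection{Logarithmic forms}

\begin{proof}[Proof of Lemma \ref{log}]
The form and a primitive of it are defined over a finitely generated $\Q$-subalgebra of $\C$. After enlarging it, we may assume that its spectrum $U$ is smooth, that the $f_i$ are units, and that the relation between the form and its primitive holds on $U$. On a smooth compactification of $U$ with normal crossing boundary, the form has logarithmic poles. By Deligne's theorem \cite[Corollaire 3.2.14]{De}, global logarithmic forms inject into the de Rham cohomology of $U$. So the form is zero.
\end{proof}

\subsection{Torsion of layered modules}

\begin{proof}[Proof of Proposition \ref{tau}]
We follow the usual construction of Whitehead torsion, with the logarithmic derivative in $u$ in place of the determinant. All commutators are graded.

\smallskip
\emph{Step 1: finite complexes.}
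Let $V=R\otimes_\C V_0$, with $\dim V_0<\infty$, be a layered module with differential $D$, where $V_0$ is compatible with the layers. We call such a module \emph{finite}. For an operator $f$ put $\dot f=[u\partial_u,f]$. The supertrace of $R$-linear endomorphisms vanishes on commutators and satisfies $\str[D,f]=d\str f$.

The operator $\dot D$ is $R$-linear and strictly triangular, and $[D,\dot D]=0$. Suppose that $V$ has a contraction $Q$, so that $[D,Q]=1$. Then $[D,Q\dot D]=\dot D$ has supertrace zero, so $\str(Q\dot D)$ is closed. Two contractions differ by an operator $[D,Q']$, and $[D,Q']\dot D=[D,Q'\dot D]$. Hence
\[
\tau(V)=[\str(Q\dot D)]\in\cH
\]
is well defined. A shift of the grading by one changes its sign. We need two properties.

(i) \emph{$\tau$ is additive for a block filtration with contractible quotients.} Let $Q_0$ be the direct sum of contractions of the quotients. Then $[D,Q_0]$ is a unipotent chain automorphism. So $Q_0[D,Q_0]^{-1}$ is a triangular contraction with the same diagonal blocks as $Q_0$.

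(ii) \emph{If $f:V\to V'$ is an isomorphism, then $\tau(V')=\tau(V)-[\str(f^{-1}\dot f)]$.} Put $\phi=f^{-1}\dot f$. Then $f^{-1}\dot D'f=\dot D+[\phi,D]$, and $[D,Q\phi]=\phi+Q[\phi,D]$. Taking supertraces gives the formula. In particular $\tau$ is unchanged if $f$ is triangular with constant diagonal blocks.

For a homotopy equivalence $f:V\to V'$ of finite modules, let $\tau(f)$ be the torsion of its cone. By (i), $\tau(f)$ is additive for block filtrations on whose quotients $f$ is a homotopy equivalence. Also by (i), $\tau(f)=\tau(V')-\tau(V)$ if $V$ and $V'$ are contractible. By (ii), $\tau(f)$ depends only on the homotopy class of $f$. The obvious contraction of the cone of the identity shows that $\tau(\mathrm{id})=0$.

We have $\tau(gf)=\tau(g)+\tau(f)$ for $f:V\to V'$ and $g:V'\to V''$. Indeed, the triangular map
\[
V\oplus V'\to V'\oplus V'',\qquad(x,y)\mapsto(fx-y,\,gy),
\]
has torsion $\tau(f)+\tau(g)$. By (ii) this does not change if we precompose with $(x,y)\mapsto(x,fx-y)$. The composition is $(x,y)\mapsto(y,\,gfx-gy)$, which has torsion $\tau(gf)$.

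If $V$ and $V'$ are constant, then $\dot D=\dot f$ on the cone. The component $V'\to V$ of a contraction of the cone is a homotopy inverse $g$ of $f$. Therefore
\begin{equation}\label{const}
\tau(f)=-[\str(g\dot f)] .
\end{equation}

\smallskip
\emph{Step 2: finite models.}
We use the homological perturbation lemma \cite{Gu}. Let $(i,\pi,h)$ be a retraction of a complex $(M,d_0)$ onto a complex $(V,d_V)$, so that
\[
\pi i=1,\qquad 1-i\pi=[d_0,h],\qquad hi=0,\quad\pi h=0,\quad h^2=0 .
\]
Suppose that $(d_0+\delta)^2=0$ and that $h\delta$ is nilpotent. Then
\[
i'=(1+h\delta)^{-1}i,\qquad\pi'=\pi(1+\delta h)^{-1},\qquad h'=h(1+\delta h)^{-1}
\]
is a retraction of $(M,d_0+\delta)$ onto $(V,\,d_V+\pi\delta i')$.

First let $P=\Lambda\otimes_\C P_0$ be perfect, and let $d_0$ be the $\Lambda$-linear extension of the differential of $P/\Lambda^+P=P_0$. Choose a retraction of $P_0$ onto its cohomology and extend it $\Lambda$-linearly. The rest $\delta$ of the differential of $P$ does not raise the degree in $P_0$, while $h$ lowers it. So $h\delta$ is nilpotent. Although $\delta$ only satisfies the Leibniz rule $[\delta,\xi]=d\xi$ for $\xi\in\Lambda$, the relations $hi=0$, $\pi h=0$, $h^2=0$ make $i',\pi',h'$ linear over $\Lambda$, and the new differential satisfies the Leibniz rule. Thus $P$ retracts onto a dg module $\Lambda\otimes_\C H(P_0)$.

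In particular, a map of perfect modules which is a quasi-isomorphism modulo $\Lambda^+$ is a homotopy equivalence, since its cone retracts onto zero.

Now let $M$ be layered. Choose such a retraction for every layer, and apply the perturbation lemma to the off-diagonal part of the differential. We obtain a retraction $(i_M,\pi_M,h_M)$ of $M$ onto a finite module $V(M)$. The formulas show that it respects every block filtration, and induces on the quotients the retractions constructed from their layers. It is constant if $M$ is constant.

\smallskip
\emph{Step 3: conclusion.}
Put $\tau(M)=\tau(V(M))$. Call a homotopy equivalence $f:M\to N$ \emph{simple} if $\tau(\pi_Nfi_M)=0$.

Properties (1) and (2) follow from Step 1. For (2), note that the cone of a map which is a homotopy equivalence on the quotients of block filtrations is contractible, by the argument in (i). Property (3) follows from Step 2 and \eqref{const}, since $\dot f=0$. Applying (2) and (3) to the identity map, we see that nothing depends on the chosen retractions.

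For (4), put $f=\pi e^{u\kappa}i$ and $g=\pi e^{-u\kappa}i$, where $(i,\pi,h)$ is the retraction of $P$. Then $g$ is a homotopy inverse of $f$, and $g\dot f$ is homotopic to $u\,\pi\kappa i$. Its supertrace lies in $u\Lambda^2$, so its class in $\cH$ is zero. Finally, (5) follows from the definition with the contraction $Q=f^{-1}$.
\end{proof}

\subsection{Nodal plane curves}

\begin{proof}[Proof of Lemma \ref{nodal}]
Polynomials of degree at most $d$ solve every Hermite interpolation problem with $2l+2$ conditions. This gives the dimension of $L$. It also shows that $L$ separates all pairs of points except the given ones, that it defines an immersion, and that the derivatives at $a_i$ and $b_i$ can be prescribed independently. So $L$ maps $\C$ onto a closed affine curve whose only singularities are $l$ ordinary nodes. By the classical generic projection argument \cite[Section IV.3]{Ha}, a general linear projection of this curve to the plane is birational and creates only ordinary nodes.
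\end{proof}

\begin{proof}[Proof of Lemma \ref{indep}]
Fix one of the values $(a_3,b_3)$. The forms belonging to the other values have no pole along $a_1=a_3$. In $W_{123}=\eta_{12}\eta_{23}\eta_{31}$ only the last factor has a pole there, and the residue is $\pm\eta_{12}\eta_{23}|_{a_1=a_3}$. The form $\eta_{23}$ is non-zero and involves only $da_2$ and $db_2$. The coefficient of $db_1$ in $\eta_{12}$ is $(b_1-a_2)^{-1}-(b_1-b_2)^{-1}\ne0$. So the residue is non-zero, which proves linear independence. In particular $W_{123}$ is a non-zero rational form in six variables, and the last assertion follows.
\end{proof}

\end{document}
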